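\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\bd}{{\mathbf d}}
\newcommand{\p}[1]{{\mathbf P}\left\{#1\right\}}
\newcommand{\e}{{\mathbf E}}
\newcommand{\Var}{{\mathbf{Var}}\,}
\newcommand{\I}[1]{{\mathbf 1}_{\{#1\}}}
\newcommand{\Op}{O_{\mathrm P}}
\newcommand{\op}{o_{\mathrm P}}
\newcommand{\Omp}{\Omega_{\mathrm P}}
\newcommand{\rem}{\medskip\noindent$\star$~}

\begin{document}

\title[The largest component for every degree sequence]{The order of the largest component of a random graph with an arbitrary degree sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be drawn uniformly from the simple graphs with degree sequence
$\bd=(d_1,\ldots,d_n)$. We determine the order of magnitude of the largest component of $G$
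for every $\bd$. We give an explicit quantity $\Lambda(\bd)$ such that the number of vertices in the largest
component, divided by $\Lambda(\bd)$, is bounded above and below in probability, uniformly in $\bd$.
Nothing is assumed about the maximum degree, the moments of $\bd$, the number of vertices of degree two,
or the distance from criticality. In particular, we locate the scaling window for all degree sequences:
it is where the second zero of $\sum_i d_i(1-e^{-(d_i-2)t})$ is
$O((\sum_{d_i\ne2}d_i^3)^{-1/3})$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\bd=(d_i)_{i=1}^n$ be a sequence of positive integers which is the degree sequence of at least one
simple graph on $[n]=\{1,\ldots,n\}$ (we call such a sequence \emph{graphical}), and let $G_\bd$ be a
uniformly random such graph. For a graph $G$, write $L(G)$ for the number of vertices in a largest
component of $G$. Let $n_k=\#\{i:d_i=k\}$, and set
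\[
m=\sum_{i=1}^n d_i,\qquad Q=\sum_{i=1}^n d_i(d_i-2),\qquad a=\Big(\sum_{i:\,d_i\ne2}d_i^3\Big)^{1/3}.
\]
Our remaining invariants come from the concave function
\[
f(t)=\sum_{i=1}^n d_i\big(1-e^{-(d_i-2)t}\big),\qquad t\in\mathbb R,
\]
which satisfies $f(0)=0$ and $f'(0)=Q$. Suppose that $n_1>0$ and that some degree exceeds two. Then $f$
has exactly two zeros, counted with multiplicity. One is $0$, and we call the other $\zeta$; it has the sign
of $Q$. If $n_1=0$ we set $\zeta=+\infty$, and if $n_1>0$ and no degree exceeds two we set $\zeta=-\infty$.
When $\zeta<0$ we also define $I\in(0,\infty]$ by
\[
e^{-I}=\inf_{\lambda\ge0}\Phi(\lambda),\qquad \text{where}\quad
\Phi(\lambda)=\frac1m\sum_{i=1}^n d_i e^{\lambda(d_i-2)} .
\]
Finally, with the convention $1/\infty=0$, let
\[
\Lambda(\bd)=
\begin{cases}
n & \text{if } \zeta\ge1,\\
n\zeta & \text{if } 1/a\le\zeta<1,\\
n/a & \text{if } |\zeta|<1/a,\\
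1+I^{-1}\log\big(2+\min(\zeta^2,1)\,|Q|\big) & \text{if } \zeta\le-1/a.
\end{cases}
\]
The main result of the paper is that $\Lambda(\bd)$ is always the order of the largest component.

\begin{thm}\label{thm:main}
For every $\varepsilon>0$ there is $K=K(\varepsilon)$ such that, for all $n$ and all graphical sequences
$\bd=(d_1,\ldots,d_n)$,
\[
\p{\Lambda(\bd)/K\le L(G_\bd)\le K\Lambda(\bd)}\ge1-\varepsilon .
\]
\end{thm}

\subsubsection*{\sc Remarks}\mbox{}

\rem Molloy and Reed \cite{mr} showed that, under regularity conditions, the sign of $Q$ decides whether
there is a component of linear size; see also \cite{jl,br}. Joos, Perarnau, Rautenbach and Reed \cite{jprr}
removed the regularity conditions, at the price of a different criterion. Their theorem says whether
$L(G_\bd)$ has order $n$. Theorem~\ref{thm:main} says what the order is when it is not $n$. We use their
result when $\zeta$ is bounded away from zero and positive, and claim nothing new in that case.
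(For the other components when a giant is present, see \cite{ary}.)

\rem Each sublinear line in the definition of $\Lambda$ was known for restricted classes of sequences.
Riordan \cite{riordan} treated the whole transition, with sharp constants, for bounded degrees.
Following Kang and Seierstad \cite{ks}, Hatami and Molloy \cite{hm} found the scaling window and the order
$n/a$ inside it, assuming that the maximum degree is smaller than $a$ by a logarithmic factor and that a positive
fraction of the degrees differ from two. Limit laws inside the window are proved in \cite{joseph,dhls1,dhls2},
and the barely supercritical case is treated in \cite{hjl}, all under moment or tail hypotheses.
Subcritical sequences with power-law tails are studied in \cite{pittel,jansonsub}. The work closest to ours
in generality is that of Coulson and Perarnau \cite{cp}, who prove subcritical upper bounds, among them one which
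allows sequences of infinite variance and is tight up to logarithmic terms. To our knowledge, matching bounds
valid for all degree sequences have not been obtained before.

\rem In general the window cannot be described in terms of $Q$ and $a$. Take $3k$ vertices of degree one, $k$ of
degree three, and one of even degree $\Delta$, where $n^{1/3}\le\Delta\le n/2$. Then $Q$ has order $a^2$
for every such $\Delta$, which in the setting of \cite{hm} would place the sequence in the window. However,
$\zeta$ has order $(\Delta/n)^{1/2}$, so the largest component has order $(n\Delta)^{1/2}$, and this takes every
value from $n^{2/3}$ to $n$. When $\Delta\gg n^{1/2}$, the configuration model for this sequence is
simple with vanishing probability.

\rem The constant $K$ must depend on $\varepsilon$, since inside the window $L(G_\bd)/\Lambda(\bd)$ can have a
limit law with unbounded support \cite{riordan}. We make no attempt to find sharp constants outside the window.

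\rem Our starting point is the note of Addario-Berry \cite{ab}. It bounds the height and width of a random tree with
an arbitrary degree sequence through a martingale analysis of the queue in a search of the tree, and it presents these
bounds as a step towards critical random graphs with given degrees. The metric scaling limit envisaged there
was established by Bhamidi and Sen \cite{bs} under a third moment condition. Theorem~\ref{thm:main}
carries the assumption-free viewpoint of \cite{ab} from trees to graphs, for the most basic statistic of the
phase transition.

\medskip
The rest of the paper proves Theorem~\ref{thm:main}. We first explore the configuration model in continuous
time, much as in \cite{jl}. We estimate how soon the queue of the exploration becomes long, and how long it then
takes to empty; the use of optional stopping here is in the spirit of \cite{np,hm}. Together with two upper bounds,
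this settles the window and the subcritical case. In the supercritical case the simple graph may be far from the
configuration model, and we use switchings to remove the vertices of large degree. The point is that their effect
need only be known up to a constant factor, even if the rest of the graph is very close to critical.

\subsection*{The configuration model and its queue}

We write $x\lesssim y$ if $x\le Cy$ for an absolute constant $C$, and $x\asymp y$ if
$x\lesssim y\lesssim x$. Along a sequence, $X=\Op(y)$ means that $X/y$ is tight, and $X=\Omp(y)$ means that $y/X$ is tight.
Let $\Delta=\max_i d_i$, $\ell=n_1+n_2$ and $m_*=m-2n_2$. For $W\subseteq[n]$ put
\[
d(W)=\sum_{v\in W}d_v,\qquad Q(W)=\sum_{v\in W}d_v(d_v-2),\qquad R(W)=\sum_{v\in W:\,d_v\ne2}d_v^3 .
\]

Give each vertex $v$ a set of $d_v$ half-edges, and match all half-edges uniformly at random. The resulting multigraph
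$G^*_\bd$ is the \emph{configuration model}. It and all our invariants are defined whenever $m$ is even.
Conditioned to be simple, $G^*_\bd$ has the law of $G_\bd$. The following result therefore lets us transfer $\Op$ and $\Omp$
bounds from $G_\bd^*$ to $G_\bd$ when $\sum_i d_i^2=O(m)$.

\begin{thm}[Janson \cite{jansonsimple}]\label{thm:simple}
For each $C$ there are $c>0$ and $m_0$ such that, if $m\ge m_0$ and $\sum_i d_i^2\le Cm$, then
$G^*_\bd$ is simple with probability at least $c$.
\end{thm}

We reveal $G^*_\bd$ in continuous time. Let $U(t)$ be the set of vertices not yet \emph{seen} at time $t$, with $U(0)=[n]$.
The \emph{queue} is the set of unmatched half-edges at seen vertices, and $A(t)$ is its size.
If $A(t)\ge1$, select a half-edge in the queue and let every other unmatched half-edge ring at rate one. The first to ring is
matched with the selected one. Either its vertex is now seen for the first time, or we have found a \emph{surplus edge}.
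If $A(t)=0$, let every unmatched half-edge ring at rate one; the vertex of the first to ring is seen, and is called a \emph{root}.
Thus the transitions of $A$ are
\[
\begin{array}{lll}
A\to A+d_v-2 & \text{at rate } d_v \text{ for each } v\in U, & \text{if } A\ge1,\\
A\to A-2 & \text{at rate } A-1, & \text{if } A\ge1,\\
A\to d_v & \text{at rate } d_v \text{ for each } v\in U, & \text{if } A=0.
\end{array}
\]
The vertices seen during one excursion of $A$ from zero form a component. At any stopping time, the matching of the remaining
half-edges is uniform. An unseen vertex $v$ is seen at rate $d_v$ whatever the state, so the times $T_v$ at which the vertices are
seen are independent exponentials with rates $d_v$. Put
\[
X_W(t)=\sum_{v\in W}(d_v-2)\I{T_v\le t},\qquad X=X_{[n]} .
\]
Then
\begin{equation}\label{eq:queue}
A(t)=X(t)-2\,\#\{\text{surplus edges by time } t\}+2\,\#\{\text{roots by time } t\}.
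\end{equation}

\begin{lem}\label{lem:fluct}
For $W\subseteq[n]$ and $t>0$,
\[
\e\sup_{u\le t}|X_W(u)-uQ(W)|\lesssim (R(W)t)^{1/2}+R(W)t^2 .
\]
\end{lem}

\begin{proof}
The process $M(u)=X_W(u)-\sum_{v\in W}d_v(d_v-2)\min(T_v,u)$ is a martingale, and
$\e M(t)^2=\sum_{v\in W}(d_v-2)^2\p{T_v\le t}\le R(W)t$. For $u\le t$, it differs from $X_W(u)-uQ(W)$ by at most
$\sum_{v\in W}d_v|d_v-2|(t-T_v)^+$, which has mean at most $R(W)t^2$. Now use Doob's inequality.
\end{proof}

\subsection*{Estimates for the function $f$}

For $0<t\le1/3$, let $W_t=\{v:d_v\le1/t\}$ and
\[
g(t)=\sum_{v:\,d_v\ne2}d_v\min(d_vt,1)^2=d([n]\setminus W_t)+t^2R(W_t).
\]
The function $g$ is non-decreasing, and $g(1/a)=a$ if $a\ge3$.

\begin{lem}\label{lem:f}
For $0<t\le1/3$ we have
\begin{gather*}
f(t)-tf'(t)\asymp g(t)\asymp 2f(t/2)-f(t),\qquad |f(t)-tQ(W_t)|\lesssim g(t),\\
\e X(t)=\int_0^te^{-2u}f'(u)\,du,\qquad \Var X(t)\lesssim g(t)/t,\\
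\e\, Q(U(t))=e^{-2t}f'(t),\qquad \Var Q(U(t))\lesssim g(t)/t^3 .
\end{gather*}
If also $f(t)\le0$, then $g(t)\lesssim nt$, $\sum_{v\in W_t}d_v^2\lesssim n$ and $m\lesssim\ell$.
\end{lem}

\begin{proof}
Vertices of degree two contribute nothing to the displayed quantities. For another vertex let $x=(d_v-2)t\ge-1/3$, so that $|x|\asymp d_vt$.
The first line follows term by term: both $1-(1+x)e^{-x}$ and $(1-e^{-x/2})^2$ have order $\min(x^2,1)$, and
$|1-e^{-x}-x|\lesssim x^2$. The means follow from $\p{T_v>t}=e^{-d_vt}$. For the variances, use independence and
$\Var\I{T_v\le t}\le\min(d_vt,e^{-d_vt})$. Finally, $f(t)\le0$ gives
$\sum_{d_v\ge3}d_v\min(d_vt,1)\lesssim n_1t$, which implies the last three bounds.
\end{proof}

For negative arguments we use the notation
\[
F_W(\lambda)=\sum_{v\in W}d_v\big(e^{\lambda(d_v-2)}-1\big),\qquad
\Gamma(\lambda)=\sum_{v=1}^n d_v\big(e^{\lambda(d_v-2)}-1\big)^2,
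\]
and $F=F_{[n]}$. Thus $F(\lambda)=-f(-\lambda)=m(\Phi(\lambda)-1)$. The function $\Gamma$ is non-decreasing on $[0,\infty)$, and
\begin{equation}\label{eq:gamma}
F(2\lambda)-2F(\lambda)=\Gamma(\lambda),\qquad \Gamma(\lambda)\gtrsim\lambda^2a^3\quad\text{for }0\le\lambda\le1 .
\end{equation}

\begin{lem}\label{lem:F}
Suppose $Q<0$. Let $\theta=-\zeta\in(0,\infty]$, $\vartheta=\min(\theta,1)$ and $I_2=\log(m/(2n_2))\in(0,\infty]$. Then
\begin{enumerate}
\item[(i)] $\vartheta a^3\lesssim|Q|$, and if $\theta>1$ then $|Q|\asymp n_1\asymp m_*$;
\item[(ii)] $\Gamma(\vartheta/2)\gtrsim\vartheta|Q|$, and $1-\Phi(\vartheta/2)\asymp1-e^{-I}\asymp\vartheta|Q|/m$;
\item[(iii)] if $\theta\le1$ then $I\asymp\theta|Q|/m$, and if $\theta>1$ then $1/I\lesssim1/\theta+1/I_2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\psi(y)=e^y-1-y$, so that $F(\lambda)=\lambda Q+\sum_vd_v\psi(\lambda(d_v-2))$. Since $F(\vartheta)\le0$,
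\begin{equation}\label{eq:psi}
\vartheta|Q|\ge\sum_vd_v\,\psi(\vartheta(d_v-2)),\qquad\text{with equality if }\theta\le1 .
\end{equation}
For $y\ge-1$ we have $y^2\lesssim\psi(y)\lesssim(e^{y/2}-1)^2$. Hence $\vartheta a^3\lesssim|Q|$, and (i) follows because
$|Q|\le n_1\le m_*\le a^3$.

The bound on $\Gamma(\vartheta/2)$ follows from the equality in \eqref{eq:psi} if $\theta\le1$, and from $\Gamma(1/2)\gtrsim n_1$
otherwise. By \eqref{eq:gamma}, $-F(\vartheta/2)\ge\Gamma(\vartheta/2)/2$. In the other direction,
$-F(\lambda)\le\min(\theta|Q|,n_1)\lesssim\vartheta|Q|$ for all $\lambda\ge0$. This proves (ii).

We have $\Phi(\lambda)\ge e^{-\lambda}$ for $\lambda\ge 0$, and $\Phi\ge1$ beyond $\theta$, so $I\le\theta$. With (ii), this gives (iii) for $\theta\le1$.
If $\theta=\infty$ then $I=I_2$. Let $1<\theta<\infty$, so that $I\gtrsim m_*/m$ by (i) and (ii). If $m_*\le m/2$ this gives $I\gtrsim I_2$.
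Otherwise $I\gtrsim1$. Also $\Phi(\theta)=1$ implies $\Phi(\theta/2)\le e^{-I_2}+2e^{-\theta/2}$, so that
$I\ge\min(I_2,\theta/2)-\log3$. Together these give $I\gtrsim\min(I_2,\theta)$.
\end{proof}

\subsection*{Rises and falls of the queue}

Let $\sigma_h=\inf\{t:A(t)\ge h\}$. Our first lemma says that a long queue produces a large component.

\begin{lem}\label{lem:fall}
Let $0<s\le t\le1$, $h\ge1$ and $q,r\ge0$. Suppose that $W$ contains every vertex of degree one, and that $Q(W)\ge-q$ and $R(W)\le r$.
Then, for an absolute constant $c_0>0$,
\[
\p{\sigma_h\le t,\ L(G^*_\bd)<c_0\ell s}\lesssim s+\frac{s(q+rt)+(rs)^{1/2}}{h}+\frac1{\ell s}.
\]
\end{lem}

\begin{proof}
Write $\sigma=\sigma_h$, work on the event $\{\sigma\le t\}$, and let $W'=W\cap U(\sigma)$. Then
$Q(W')\ge-q-\sum_{v\in W:\,d_v\ge3}d_v^2\I{T_v\le t}$, and the last sum has mean at most $rt$.
Let $D=\sup_{u\le s}|X_{W'}(\sigma+u)-uQ(W')|$. By Lemma~\ref{lem:fluct} and the strong Markov property, $D$ has conditional mean
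$O((rs)^{1/2}+rs^2)$. Let $\beta$ count the surplus edges found in $(\sigma,\sigma+s]$ from states with $A<h+2$. Its conditional
mean is at most $2hs$.

Suppose that the queue first empties after $\sigma$ at a time $\tau\le\sigma+s$. Let $\rho\le\tau$ be the last time with $A(\rho-)\ge h$.
Downward jumps have size at most two, so all surplus edges found in $[\rho,\tau]$ are counted by $\beta$. Vertices outside $W$ do not
decrease $X$. Applying \eqref{eq:queue} on $[\rho,\tau]$ gives
\[
h\le s\max(-Q(W'),0)+2D+2\beta .
\]
By Markov's inequality, the probability of this is bounded by a constant times the first two terms in the statement.

If the queue does not empty, all vertices seen in $(\sigma,\sigma+s]$ lie in one component. Except with probability $O(1/\ell)$, at least
$e^{-2}\ell/2$ vertices of degree at most two are unseen at time $1$, and hence at time $\sigma$. Given the past at time $\sigma$, each unseen vertex is seen in
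$(\sigma,\sigma+s]$ independently, with probability at least $s/2$. Chebyshev's inequality completes the proof.
\end{proof}

The queue can become long either through a large deviation or because of its drift. We treat these in turn.

\begin{lem}\label{lem:rise}
Let $\mu>0$ satisfy $F(\mu)\ge0$, and let $h\ge1$ satisfy $h\min(4\mu,1)\le\Gamma(\mu)/4$. Then for all $t>0$,
\[
\p{\sigma_h>t}\lesssim\frac{e^{2\mu(h+\Delta)}}{t\,\Gamma(\mu)}+t\Big(\Delta+\frac1\mu\Big).
\]
\end{lem}

\begin{proof}
Write $\Gamma=\Gamma(\mu)$, and let $Z(u)=\sum_{v:\,d_v\ge3}d_v(e^{2\mu(d_v-2)}-1)\I{T_v\le u}$. By \eqref{eq:gamma},
$F_{U(u)}(2\mu)\ge\Gamma-Z(u)$. For $d_v\ge3$ and $y=\mu(d_v-2)$ we have
\[
d_v\,\frac{e^{2y}-1}{(e^y-1)^2}\le d_v\Big(1+\frac2y\Big)\le\Delta+\frac6\mu ,
\]
so $\e Z(t)\le t(\Delta+6/\mu)\Gamma$. If $\sigma'$ is the first time at which $Z>\Gamma/2$, then
$\p{\sigma'\le t}\le2t(\Delta+6/\mu)$. Before time $\min(\sigma_h,\sigma')$, the drift of $e^{2\mu A}$ is at least
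\[
e^{2\mu A}\big(F_{U}(2\mu)-h(1-e^{-4\mu})\big)\ge\Gamma/4 ,
\]
both when $A\ge1$ and when $A=0$. Since $A\le h+\Delta$ up to and including time $\sigma_h$, optional stopping gives
$\e\min(\sigma_h,\sigma',t)\le4e^{2\mu(h+\Delta)}/\Gamma$. The result follows from Markov's inequality.
\end{proof}

\begin{cor}\label{cor:drift}
Fix $c,C>0$. Suppose that, along a sequence, $t\to0$, $\gamma t\to\infty$, $\ell t\to\infty$, $f(t)\ge c\gamma$ and $g(t)\le C\gamma$.
Then $L(G^*_\bd)=\Omp(\ell t)$, uniformly over such sequences.
\end{cor}

\begin{proof}
By concavity $f\ge0$ on $[0,t]$, so Lemma~\ref{lem:f} and integration by parts give $\e X(t)\ge e^{-2t}f(t)\ge c\gamma/2$.
Also $\Var X(t)=o(\gamma^2)$. Let $h=c\gamma/4$. The number $\beta$ of surplus edges found by time $t$ from states with $A<h$ has mean at most
$ht=o(\gamma)$. If $\sigma_h>t$ then $h>X(t)-2\beta$ by \eqref{eq:queue}, so $\p{\sigma_h>t}\to0$.
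Now apply Lemma~\ref{lem:fall} with $W=W_t$ and $s=\delta t$. By Lemma~\ref{lem:f} we may take $q=O(\gamma/t)$ and $r=O(\gamma/t^2)$, so
$\p{L(G^*_\bd)<c_0\delta\ell t}=O(\delta)+o(1)$.
\end{proof}

\subsection*{Upper bounds for the configuration model}

We begin with a version of a path count due to Janson \cite{jansonsusc}.

\begin{lem}\label{lem:paths}
Suppose $Q(W)\le-q<0$ and $v\notin W$. The expected number of vertices of $W$ that can be reached from $v$ by a path of $G^*_\bd$
lying in $W\cup\{v\}$ is at most $d_vm/q$.
\end{lem}

\begin{proof}
Let $k$ be the number of vertices in $W$ of degree at least two, so $2k\le m-1$. Let $S=\sum_{u\in W}d_u(d_u-1)$, so $S=Q(W)+d(W)\le m-1-q$.
The expected number of such paths with $j\le k$ internal vertices is at most
\[
\frac{d_v}{\prod_{i=0}^{j-1}(m-1-2i)}\sum_{\substack{u_1,\ldots,u_j\in W\\ \text{distinct}}}\ \prod_{i=1}^jd_{u_i}(d_{u_i}-1)
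\le d_v\prod_{i=0}^{j-1}\frac{S(1-i/k)}{m-1-2i}\le d_v\Big(\frac S{m-1}\Big)^j ,
\]
where the first inequality is Maclaurin's. Sum over $j\ge0$.
\end{proof}

\begin{prop}\label{prop:upper}
Let $0<s\le1/3$ satisfy $f(s)\le0$, and let $\gamma=-sf'(s)$. Then for $K\ge1$,
\[
\p{L(G^*_\bd)>Kms}\lesssim\frac1K+\frac1{s\gamma}.
\]
\end{prop}

\begin{proof}
We may assume $s\gamma\ge1$. By Lemma~\ref{lem:f}, $g(s)\lesssim\gamma$ and $sQ(W_s)\lesssim\gamma$. Run the exploration until time $s$.
The expected number of vertices seen is at most $ms$. Applying \eqref{eq:queue} from the time of the most recent root,
\[
A(s)\le2+d([n]\setminus W_s)+s\max(Q(W_s),0)+2\sup_{u\le s}|X_{W_s}(u)-uQ(W_s)| .
\]
Since $R(W_s)\le g(s)/s^2$, Lemma~\ref{lem:fluct} gives $\e A(s)\lesssim\gamma+(\gamma/s)^{1/2}\lesssim\gamma$.

Let $q=\gamma/(4s)\ge2$. By Lemma~\ref{lem:f}, $Q(U(s))$ has mean at most $-2q$ and variance $O(\gamma/s^3)$. So, except with probability
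$O(1/(s\gamma))$, we have $Q(U(s))\le-q$. Work on this event, and note that it forces $q\le m$.

Gather the queue into one new vertex of degree $A(s)$. The unexplored part is then a configuration model. By Lemma~\ref{lem:paths}, the
number of unseen vertices connected to the queue has conditional mean at most $A(s)m/q$, and the expectation of this is $O(ms)$.
For $v\in U(s)$ we have $Q(U(s)\setminus\{v\})\le-q/2$. By Lemma~\ref{lem:paths} again, the sum of the squared sizes of the components contained in
$U(s)$ has conditional mean at most $n+2m^2/q\lesssim m^2s^2$. Any other component consists of seen vertices and vertices connected to the queue.
The result follows from Markov's inequality.
\end{proof}

Below the window we need an exponential bound. Sampling without replacement could in principle increase the drift, by using up vertices of degree one.
The next proof shows that, while a component is still being explored, this effect is always offset by the loss of vertices of larger degree.

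\begin{lem}\label{lem:tail}
Let $\lambda>0$, and suppose that $\phi=\Phi(\lambda)+\min(\lambda,1)/m<1$. Then for every integer $k\ge1$,
\[
\p{L(G^*_\bd)>k}\le\frac{\sum_v(e^{\lambda d_v}-1)}{k\,(\phi^{-k}-1)} .
\]
\end{lem}

\begin{proof}
Start the exploration with $v$ as the first root. Let $S_i$ consist of $v$ and the next $i$ vertices seen, and let
$Y_i=2+\sum_{w\in S_i}(d_w-2)$. Then $Y_0=d_v$, and $Y$ decreases by at most one at each step. With $\tau=\inf\{i:Y_i=0\}$, the component of $v$ has at most
$\tau+1$ vertices, by \eqref{eq:queue}.

Let $\kappa=1-e^{-\lambda}$. For every integer $d\ge1$ we have $d(e^{\lambda(d-2)}-1)\ge\kappa(d-2)$. So for $i<\tau$ we have
$F_{S_i}(\lambda)\ge\kappa(Y_i-2)\ge-\kappa$, and $U=[n]\setminus S_i$ satisfies $F_U(\lambda)\le F(\lambda)+\kappa<0$. In particular $U$ is not empty, so $\tau$ is finite.
The next vertex is chosen from $U$ in proportion to its degree, so the conditional mean of $e^{\lambda(Y_{i+1}-Y_i)}$ is
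\[
1+F_U(\lambda)/d(U)\le1+(F(\lambda)+\kappa)/m\le\phi .
\]
Thus $\phi^{-i}e^{\lambda Y_i}$, stopped at $\tau$, is a supermartingale, and $\e\phi^{-\tau}\le e^{\lambda d_v}$. Markov's inequality for
$\phi^{-\tau}-1$ gives $\p{\tau\ge k}\le(e^{\lambda d_v}-1)/(\phi^{-k}-1)$. If $L(G^*_\bd)>k$ then more than $k$ vertices lie in components of size greater
than $k$, and the lemma follows by summing over $v$.
\end{proof}

\subsection*{Bounding the largest component}

To prove Theorem~\ref{thm:main}, it suffices to show that every sequence of graphical sequences has a subsequence along which
$L(G_\bd)=\Op(\Lambda)$ and $L(G_\bd)=\Omp(\Lambda)$, where $\Lambda=\Lambda(\bd)$. We may assume that $n\to\infty$, and we pass to further subsequences without comment.
Either $m_*$ is bounded, or $m_*\to\infty$ and then $a\to\infty$. In the latter case we may assume that $\zeta$ and $a\zeta$ converge in $[-\infty,\infty]$.
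This leaves five cases. From now on, implicit constants may depend on the sequence, but not on $n$ or on the parameters $K$, $K_0$ and $\delta$.

\medskip\noindent\emph{Case 1: $m_*$ is bounded.}
Here $a$ and $Q$ are bounded and $\Lambda\asymp n$; for $\zeta\le-1/a$ this follows from Lemma~\ref{lem:F}(ii). Lemma~\ref{lem:fall}, with $W=[n]$, $h=t=1$ and $s=\delta$,
gives $\p{L(G^*_\bd)<c_0\delta\ell}=O(\delta^{1/2})+o(1)$. Since $\ell\sim n$, Theorem~\ref{thm:simple} shows that $L(G_\bd)=\Omp(n)$.

\medskip\noindent\emph{Case 2: $m_*\to\infty$ and $\lim\zeta>0$.}
Again $\Lambda\asymp n$. We use the following result.

\begin{thm}[Joos, Perarnau, Rautenbach and Reed \cite{jprr}]\label{thm:jprr}
Order the degrees so that $d_1\le\cdots\le d_n$. Let $j$ be the least index with $\sum_{i\le j}d_i(d_i-2)>0$, or $j=n$ if there is none.
For each $\varepsilon>0$ there is $c>0$ such that, if $m_*\to\infty$ and $\sum_{i\ge j}d_i\ge\varepsilon m_*$, then $\p{L(G_\bd)\ge cn}\to1$.
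\end{thm}

Fix $t\in(0,1]$ with $t<\lim\zeta$, and let $D=\sum_{i\ge j}d_i$. If $|x|\ge t$ then $1-e^{-x}\le x-t^2/3$. As $\sum_{i<j}d_i(d_i-2)\le0$, it follows that
$0\le f(t)\le D-t^2(m_*-D)/3$. So $D\gtrsim m_*$, and Theorem~\ref{thm:jprr} applies.

\medskip\noindent\emph{Case 3: $a\to\infty$ and $a|\zeta|\le C_0$ for a constant $C_0\ge1$.}
Since $f(\zeta)=0$ and $|\zeta(d_v-2)|\le C_0$ for all $v$, Taylor's theorem gives $|Q|\lesssim|\zeta|a^3\lesssim a^2$. Lemma~\ref{lem:f} with $t=C_0/a$ gives
$m\asymp\ell\asymp n$ and $\sum_v d_v^2\lesssim n+a\,g(t)\lesssim n$. Hence $a\lesssim n^{1/2}$, and by Theorem~\ref{thm:simple} it is enough to study $G^*_\bd$.
We have $\Lambda\asymp n/a$. Indeed, this is clear unless $\zeta\le-1/a$, and then Lemma~\ref{lem:F} gives $|Q|\asymp a^2$ and $I\asymp a/m$.

Fix $K\ge C_0$. For $s=K/a$ we have $f(s)\le0$ and $-sf'(s)\gtrsim g(s)\ge a$. Proposition~\ref{prop:upper} gives
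$\p{L(G^*_\bd)>K^2m/a}\lesssim1/K$, which is the upper bound.

For the lower bound let $h=a/(2K)$. If $\Delta\ge a/K$, then a given vertex of degree $\Delta$ is seen by time $K^2/a$ except with probability at most $e^{-K}$,
and at that moment $A\ge\Delta-1\ge h$. If $\Delta<a/K$, apply Lemma~\ref{lem:rise} with $\mu=K/a$ and $t=1/a$. Here $F(\mu)\ge0$, and
$\Gamma(\mu)\gtrsim K^2a$ by \eqref{eq:gamma}. In either case $\p{\sigma_h>K^2/a}\lesssim1/K$. Lemma~\ref{lem:fall}, with $W=[n]$, $t=K^2/a$ and $s=\delta/a$, now gives
\[
\p{L(G^*_\bd)<c_0\delta\ell/a}\lesssim1/K+K^3\delta+K\delta^{1/2}+o(1).
\]
Choosing $K$ large and then $\delta$ small proves that $L(G^*_\bd)=\Omp(n/a)$.

\medskip\noindent\emph{Case 4: $a\to\infty$ and $a\zeta\to-\infty$.}
Since $Q<0$, we have $\sum_vd_v^2\le2m$ and $m\asymp\ell\asymp n$, so again it is enough to study $G^*_\bd$. Use the notation of Lemma~\ref{lem:F}, and put
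$N=\vartheta^2|Q|$. Then $N\gtrsim(\vartheta a)^3\to\infty$, and $\Lambda\asymp1+I^{-1}\log N$.

We first prove the upper bound. Suppose that $I$ is bounded, so that $I\asymp\vartheta|Q|/m$. Apply Lemma~\ref{lem:tail} with $\lambda=\vartheta/2$. By Lemma~\ref{lem:F}(ii), and since $|Q|\to\infty$,
we have $\phi\le e^{-cI}$ for some constant $c>0$. Also $F(\lambda)\le0$ implies $\sum_v(e^{\lambda d_v}-1)\lesssim\vartheta m$. For $k=\lceil2(cI)^{-1}\log N\rceil$, we get
\[
\p{L(G^*_\bd)>k}\lesssim\vartheta mI\,N^{-2}\lesssim1/N .\]
Suppose instead that $I\to\infty$. Then $N\asymp m$ by Lemma~\ref{lem:F}(ii). Let $\lambda$ be the smaller of $\log m$ and the point of $(0,\infty]$ at which $\Phi$ attains its infimum.
Only vertices of degree one contribute a decreasing term to $\Phi$, so $\Phi(\lambda)\le e^{-I}+1/m$. Hence $\phi\le\exp(-\min(I,\log m)/2)$ for large $n$. Moreover
$\sum_ve^{\lambda d_v}\le e^{2\lambda}m\Phi(\lambda)\le m^3$. For $k=\lceil8(1+I^{-1}\log m)\rceil$ we have $\phi^{-k}\ge m^4$, and so $\p{L(G^*_\bd)>k}\to0$.

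For the lower bound, by Lemma~\ref{lem:F}(i) and (iii) it suffices to prove that
\begin{equation}\label{eq:two}
L(G^*_\bd)=\Omp\Big(\frac{n\log N}{\theta|Q|}\Big)\quad\text{if }\theta<\infty,\qquad
L(G^*_\bd)=\Omp\Big(\frac{\log m_*}{I_2}\Big)\quad\text{if }\theta>1 .
\end{equation}
We may assume in each case that the quantity in brackets tends to infinity.

To prove the first bound, let $h=(\log N)/(16\theta)$. If $\theta\le1$ then $h\vartheta\to\infty$. If $\theta>1$ and $h$ is bounded, then $\log N\lesssim\theta$; in this situation the term $(\log N)/\theta$
contributes $O(1)$ to $\Lambda$, and the first bound in \eqref{eq:two} is not needed. So assume that $h\vartheta\to\infty$. If $\Delta\ge h$, then with high probability a vertex of degree $\Delta$ is seen by time $\vartheta$.
If $\Delta<h$, apply Lemma~\ref{lem:rise} with $\mu=\theta$ and $t=\vartheta N^{-1/2}$. This is allowed, since $\Gamma(\theta)\gtrsim N/\vartheta$ and $h\min(4\theta,1)\lesssim\log N$. It gives
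\[
\p{\sigma_h>t}\lesssim N^{1/4}N^{-1/2}+N^{-1/2}\log N\to0 .
\]
In either case $\sigma_{h-1}\le\vartheta$ with high probability. Now use Lemma~\ref{lem:fall} at height $h-1$, with $W=[n]$, $q=|Q|$, $r=a^3\lesssim|Q|/\vartheta$, $t=\vartheta$ and
$s=\delta h/|Q|=o(\vartheta)$. We obtain
\[
\p{L(G^*_\bd)<c_0\delta\ell h/|Q|}\lesssim\delta+\Big(\frac{\delta}{h\vartheta}\Big)^{1/2}+\frac1{\delta h}+o(1)=\delta+o(1),
\]
as required.

The second bound in \eqref{eq:two} comes from a path of vertices of degree two. Let $k=\lfloor(\log m_*)/(4I_2)\rfloor$. By Bernoulli's inequality
$n_2I_2\ge\log(1+m_*/2)\ge\frac12\log m_*$, so $k\le n_2/2$. Among the $m_*$ half-edges at vertices of degree other than two, let $Y$ count those from which the matching leads successively through
$k$ vertices of degree two. Each has this property with probability
\[
p_k=\prod_{i=0}^{k-1}\frac{2n_2-2i}{m-1-2i}\ge\Big(1+\frac{m_*}{n_2}\Big)^{-k}\ge e^{-2kI_2}\ge m_*^{-1/2}.
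\]
The factors decrease with $i$, so two given half-edges start disjoint such paths with probability $p_{2k}\le p_k^2$. Two such paths meet only if they start from the two ends of one maximal path of vertices of degree two.
Hence $\Var Y\le2\,\e Y$, while $\e Y\ge m_*^{1/2}$. So $Y>0$ with high probability, and then $L(G^*_\bd)\ge k$.

\medskip
It remains to treat \emph{Case 5}, in which $\zeta\to0$ and $a\zeta\to+\infty$. This is the case in which Theorem~\ref{thm:simple} may not apply to $\bd$.

\subsection*{Large degrees and switchings}

Assume that $\zeta\to0$ and $a\zeta\to\infty$, so that $\Lambda=n\zeta$. Write $G=G_\bd$, $V=W_\zeta$, $B=[n]\setminus V$, $H=d(B)$ and $\gamma=g(\zeta)$.
Since $f(\zeta)=0$, Lemma~\ref{lem:f} gives $m\asymp\ell\asymp n$ and
\begin{gather}
H\le\gamma\lesssim m\zeta,\qquad \gamma\zeta\ge a\zeta\to\infty,\qquad f(\zeta/2)\asymp\gamma\asymp-\zeta f'(\zeta),\label{eq:scale}\\
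\sum_{w\in V}d_w^2\lesssim m,\qquad \sum_{w\in V}d_w^3\lesssim\frac m\zeta,\qquad R(V)\le\frac\gamma{\zeta^2},\qquad |Q(V)|\lesssim\frac\gamma\zeta .\label{eq:low}
\end{gather}
The next lemma is a standard application of switchings \cite{mckay}; much more general estimates are in \cite{go}.

\begin{lem}\label{lem:edges}
Uniformly over sets $E$ of at most three pairs of vertices,
\[
\p{E\subseteq G}\le(1+o(1))\prod_{uv\in E}\frac{d_ud_v}m .
\]
If $d_ud_v=o(m)$, then $\p{uv\in G}=(1+o(1))d_ud_v/m$, uniformly.
\end{lem}

\begin{proof}
Let $J$ be the sum of the $\Delta+1$ largest degrees. By \eqref{eq:scale} and \eqref{eq:low}, $\Delta=o(m)$, and by Cauchy--Schwarz $J\le H+O((\Delta m)^{1/2})=o(m)$.

Let $E'$ consist of at most two pairs, and consider a graph containing $E'$ and a further edge $uv$. Choose an oriented edge $xy\notin E'$ such that $x$ is neither $u$ nor a neighbour of $u$,
and $y$ is neither $v$ nor a neighbour of $v$. There are at least $m-2J-4$ choices. Replacing $uv,xy$ by $ux,vy$ gives a simple graph with the same degrees that contains $E'$. Each graph arises in this way
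at most $d_ud_v$ times. So $\p{uv\in G\mid E'\subseteq G}\le d_ud_v/(m-2J-4)$, and the first claim follows.

Conversely, if $uv\notin G$, there are $d_ud_v$ pairs $(x,y)$ with $ux,vy\in G$. We can replace $ux,vy$ by $uv,xy$ unless $x=y$ or $xy\in G$, and each graph containing $uv$ arises at most $m$ times.
By the first claim, the expected number of pairs with $x\in B$ or $y\in B$ is $O(d_ud_vH/m)$. By the first claim and \eqref{eq:low}, the expected number with $x,y\in V$ and either $x=y$ or $xy\in G$ is $O(d_ud_v/m)$.
Thus $m\,\p{uv\in G}\ge d_ud_v(\p{uv\notin G}-o(1))$, which gives the second claim.
\end{proof}

To \emph{expose} a set $B'\subseteq B$ is to reveal all edges of $G$ with an endpoint in $B'$. Given these edges, $G-B'$ is a uniformly random simple graph with the remaining degrees; we discard any vertex whose remaining degree is zero.
The remaining degrees sum to $m-o(m)$, and at most $H=o(n)$ of them have changed. When $B'=B$, Theorem~\ref{thm:simple} applies to $G-B$ by \eqref{eq:low}. Note also that merging a set of vertices of a configuration model
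into one vertex gives another configuration model.

For $w\in V$ let $e(w)$ be the number of neighbours of $w$ in $B$, and let $S=\{w\in V:e(w)\ge1\}$. Then $|S|\le H$, and Lemma~\ref{lem:edges} and \eqref{eq:low} give
\begin{equation}\label{eq:S}
\e\, d(S)\lesssim\gamma,\qquad \e\sum_{w\in S}d_w^2\lesssim\gamma/\zeta .
\end{equation}

\medskip\noindent\emph{The upper bound.}
Expose $B$, and merge $S$ into a single vertex of $G-B$. Then $L(G)$ exceeds the size of the largest component of the merged graph by at most $|B|+|S|\lesssim n\zeta$.
Let $\tilde f$ be the function $f$ for the merged degree sequence. For $0<s\le1/3$, the contribution to $f(s)$ of a vertex $v$ lies between $-1$ and $d_v$, and is non-negative if $v\in B$. So $\tilde f(s)\le f(s)+2d(S)$.

Take $s=K\zeta$ with $K\ge2$. By concavity and \eqref{eq:scale}, $-f(s)\ge-(K-1)\zeta f'(\zeta)\gtrsim K\gamma$. By \eqref{eq:S}, except with probability $O(1/K)$ we therefore have $-\tilde f(s)\gtrsim K\gamma$.
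On this event, concavity gives $-s\tilde f'(s)\ge-\tilde f(s)\gtrsim K\gamma$. Since $\gamma\zeta\to\infty$, Proposition~\ref{prop:upper} and Theorem~\ref{thm:simple} show that $L(G)=\Op(n\zeta)$.

\medskip\noindent\emph{The lower bound.}
For $K\ge1$ let $B_K=\{v\in B:d_v>Km/\gamma\}$. By a diagonal argument we may assume that $d(B_K)/\gamma\to b_K$ for each positive integer $K$. The numbers $b_K$ decrease to a limit $b\in[0,1]$.
If $b=0$, we show that the largest degrees can be deleted. If $b>0$, we show that they are connected to one another and start a long excursion of the queue.

\medskip
Suppose that $b=0$. Fix integers $K\ge K_0\ge1$ and expose $B_K$. We have $\sum_{v\notin B_K}d_v^2\lesssim m+KmH/\gamma\lesssim Km$, so Theorem~\ref{thm:simple} applies to $G-B_K$, with a constant depending on $K$.
Let $\tilde f$ and $\tilde g$ be the functions $f$ and $g$ for the remaining degrees. Lowering the degree of $w$ changes its contribution to $f(\zeta/2)$ by at most $2d_w$. By Lemma~\ref{lem:edges},
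\begin{align*}
\e\,|f(\zeta/2)-\tilde f(\zeta/2)|&\lesssim d(B_K)+\sum_{w\notin B_K}d_w\min\Big(1,\frac{d_w\,d(B_K)}m\Big)\\
&\lesssim K_0\,d(B_K)+d(B_{K_0}).
\end{align*}
For the second inequality, split the sum into the parts $w\in V$, $w\in B\setminus B_{K_0}$ and $w\in B_{K_0}$, and use \eqref{eq:low} on the first part and $H\le\gamma$ on the second.
The last expression is $(K_0b_K+b_{K_0}+o(1))\gamma$, which is an arbitrarily small multiple of $\gamma$ if we choose first $K_0$ and then $K$ large. So, by \eqref{eq:scale}, with probability as close to one as we wish,
$\tilde f(\zeta/2)\ge f(\zeta/2)/2\gtrsim\gamma$. Lowering a degree increases its contribution to $g$ only when the degree falls from two to one, so $\tilde g(\zeta/2)\le\gamma+H\zeta^2\lesssim\gamma$.
Corollary~\ref{cor:drift} with $t=\zeta/2$, together with Theorem~\ref{thm:simple}, now gives $L(G)=\Omp(n\zeta)$.

\medskip
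Suppose finally that $b>0$. Choose $K_n\to\infty$ so slowly that $B'=B_{K_n}$ satisfies $H':=d(B')\ge b\gamma/2$. Then $|B'|\le H'\gamma/(K_nm)$, and so $|B'|m=o(H'^2)$.
Expose $B$, and let $G_B$ be the graph formed by the exposed edges.

\begin{lem}\label{lem:connect}
Some component of $G_B$ contains a set $B_0\subseteq B'$ with $d(B_0)=(1-\op(1))H'$.
\end{lem}

\begin{proof}
Consider the quadruples $(u,x,w,y)$ such that $ux,wy\in G$ and such that $u,w\in B'$ lie in different components of $G_B$. Their number is $H'^2-\sum_Cd(C\cap B')^2$, where the sum is over the components of $G_B$.
It suffices to show that the expected number of quadruples is $o(H'^2)$. The four vertices of a quadruple are distinct, and $uw\notin G$.

If $xy\in G$, then both $x$ and $y$ lie in $V$. By Lemma~\ref{lem:edges} and \eqref{eq:low}, the expected number of quadruples of this kind is $O(H'^2/m)$.

If $xy\notin G$, replace $ux,wy$ by $uw,xy$ to obtain a simple graph $G'$ with the same degrees. For each possible $G'$, fix in advance a maximal spanning forest of the subgraph of $G'$ induced by $B'$.
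This forest contains a path from $u$ to $w$. The path must use $uw$ or $xy$, as all its other edges belong to $G_B$. So one of these two edges lies in the forest, and each $G'$ arises at most $4|B'|m$ times.
The expected number of quadruples of this kind is therefore at most $4|B'|m=o(H'^2)$.
\end{proof}

We may take $B_0$ to be determined by $G_B$. Let $S_0$ be the set of $w\in V$ that have exactly one neighbour in $B$, this neighbour being in $B_0$. All of $S_0$ lies in one component of $G$.
By Lemma~\ref{lem:edges} and \eqref{eq:low}, both the number of edges inside $B$ and $\sum_{w\in V}e(w)(e(w)-1)$ have mean $O(H^2/m)=o(\gamma)$. Hence $|S_0|=(1-\op(1))H'$.
If $\gamma\gtrsim m\zeta$ this already gives $L(G)=\Omp(n\zeta)$, so assume that $\gamma=o(m\zeta)$.

We claim that the total remaining degree of $S_0$ satisfies
\begin{equation}\label{eq:A0}
A_0:=\sum_{w\in S_0}(d_w-1)\ge(1-\op(1))H' .
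\end{equation}
For $v\in B'$ let $Z_v=\sum_{w\in V}(d_w-1)\I{vw\in G}$, and let $Z=\sum_{v\in B'}Z_v$. For $v\in B'$ and $w\in V$ we have $d_vd_w\le\gamma/\zeta=o(m)$. Also, by \eqref{eq:low},
$\sum_{w\in V}d_w(d_w-1)=m-H+Q(V)\sim m$. So Lemma~\ref{lem:edges} and \eqref{eq:low} give
\[
\e Z\sim H',\qquad \e Z^2\le(1+o(1))H'^2+O(H'/\zeta),\qquad \e Z_v^2\lesssim d_v^2+d_v/\zeta\lesssim d_v^2 .
\]
As $H'\zeta\to\infty$, the first two estimates give $Z=(1+\op(1))H'$. By the third, Cauchy--Schwarz and Lemma~\ref{lem:connect},
\[
\sum_{v\in B'\setminus B_0}Z_v\le\Big(d(B'\setminus B_0)\sum_{v\in B'}Z_v^2/d_v\Big)^{1/2}=\op(H') .
\]
The vertices with more than one neighbour in $B$ contribute at most $\sum_{w\in V}d_we(w)(e(w)-1)$ to $Z$. This has mean $O(H^2/(m\zeta))=o(\gamma)$, and \eqref{eq:A0} follows.

Now merge $S_0$ into a single vertex of degree $A_0$, and explore the configuration model on the resulting degrees. Let $W$ be the set of all other vertices. For the new degrees, \eqref{eq:low} and \eqref{eq:S} give
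\[
Q(W)\ge-\Op(\gamma/\zeta),\qquad R(W)\le\gamma/\zeta^2+H\lesssim\gamma/\zeta^2,
\]
and at least $\ell-H\gtrsim n$ vertices have degree one or two. Let $h=b\gamma/4$. By \eqref{eq:A0}, and since $\gamma\zeta\to\infty$, with high probability the merged vertex is seen by time $\zeta$, and so $\sigma_h\le\zeta$.
Lemma~\ref{lem:fall}, with $t=\zeta$ and $s=\delta\zeta$, shows that the largest component has size $\Omp(n\zeta)$. By Theorem~\ref{thm:simple}, the same holds for the graph obtained from $G-B$ by merging $S_0$.
Since $S_0$ lies in one component of $G$, so does every component of this merged graph. Hence $L(G)=\Omp(n\zeta)$, which completes the proof of Theorem~\ref{thm:main}. \qed

\end{document}
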